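\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\fix}{\mbox{ fix }}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\tI}{\widetilde{I}}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\coker}{coker}

\title[The stable mapping class group of 4-manifolds]{The stable mapping class group of 4-manifolds with arbitrary fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

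\begin{document}

\begin{abstract}
We describe the mapping class group of a smooth compact oriented 4--manifold with fundamental group $\pi$ after stabilization by $S^2\times S^2$. Its Torelli subgroup is computed by an exact sequence which compares a Madsen--Tillmann spectrum with the Hermitian $K$--groups $KU_1(\Z\pi)$ and $KU_2(\Z\pi)$. The computation is exact when $\pi$ has no element of order two, and holds modulo a subgroup of exponent dividing $4$ in general. We also determine which automorphisms of the tangential 2--type are stably realized by diffeomorphisms. For 2--handlebodies we obtain a rational formula for the stable Torelli group in terms of $\Wh_2(\pi)$ and $L_2(\Z\pi)$, valid for every $\pi$. Finally, we show that Quinn's theorem that pseudo-isotopy implies stable isotopy fails for closed 4--manifolds which are not simply connected.
\end{abstract}
\maketitle

\section{Introduction}

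The subject of this paper is the group
\[
\Gamma(M)=\pi_0\Diff(M\fix\partial M)
\]
for a smooth compact oriented 4--manifold $M$, with no restriction on the fundamental group. Kreck \cite{Kreck99} classified such manifolds up to connected sum with copies of $S^2\times S^2$. We treat the corresponding problem for their diffeomorphisms. The simply connected case was solved by Giansiracusa \cite{Gia} and Saeki \cite{Saeki}: after stabilization a diffeomorphism is determined by its effect on homology, so the stable Torelli group vanishes.

For a general fundamental group $\pi$ the stable Torelli group can be large. We show that it measures the difference, in degrees one and two, between the bordism theory of families of 4--manifolds and the Hermitian $K$--theory of the ring $\Z\pi$. Roughly speaking, a relation among elementary unitary matrices over $\Z\pi$ gives a diffeomorphism which acts trivially on homology, and this diffeomorphism is stably isotopic to the identity exactly when the relation comes from a bundle of 4--manifolds over a surface.

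We draw two consequences. The first is a rational formula, which shows that stable isotopy in dimension four detects homology of $\pi$ in arbitrarily high degrees. The second is an example of a diffeomorphism of a closed 4--manifold which is pseudo-isotopic to the identity, but is not isotopic to the identity after any number of stabilizations.

\section{Overview and statement of results}

Throughout, $M$ is a smooth compact connected oriented 4--manifold with a base point in its nonempty boundary. A closed manifold is treated by deleting an open ball. We write
\[
\pi=\pi_1M,\qquad \Lambda=\Z\pi,\qquad A=\pi_2M,
\]
and give $\Lambda$ the involution $\gamma\mapsto\gamma^{-1}$. Let $W_g$ be the connected sum of $g$ copies of $S^2\times S^2$. Put $M_0=M$, and obtain $M_{g+1}$ from $M_g$ by gluing on $(\partial M\times I)\#W_1$, with the sum formed next to the base point. Extension by the identity defines the \emph{stable mapping class group} $\Gamma_\infty(M)=\colim_g\Gamma(M_g)$.

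Let us recall what is known. The simply connected theorem rests on three results. Wall \cite{Wall64a} realized the isometries of the intersection form, Kreck \cite{Kreck79} classified diffeomorphisms up to pseudo-isotopy, and Quinn \cite{Quinn} (see \cite{GGHKP}) showed that pseudo-isotopy implies stable isotopy. General boundaries are treated in \cite{Saeki, OP}. For other fundamental groups, Gabai \cite{Gabai} proved that a pseudo-isotopy yields a stable isotopy when its Hatcher--Wagoner invariant in $\Wh_2(\pi)$ vanishes. Stong and Wang \cite{SW} classified homeomorphisms up to pseudo-isotopy for $\pi=\Z$. Krannich and Kupers \cite{KK} showed that homotopy implies pseudo-isotopy for closed orientable manifolds with free fundamental group, and that this fails for some other groups. Orson, Powell and Randal-Williams \cite{OPRW} compared smooth and topological pseudo-isotopy. As is pointed out in \cite{GOP}, a classification has been available only for $\pi=1$ and $\pi=\Z$.

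We first need a substitute for the intersection form. Let $M\to P$ be the second Postnikov stage, and let $w\in H^2(P;\Z/2)$ be the class which pulls back to $w_2(M)$. Let $B$ be the homotopy fibre of
\[
w+w_2\colon P\times BSO(4)\longrightarrow K(\Z/2,2),
\]
and let $\theta\colon B\to BSO(4)$ be the projection. This is the \emph{tangential 2--type} of $M$. A \emph{$\theta$--structure} on an oriented manifold of any dimension is a map to $P$ together with a homotopy between the pullback of $w$ and $w_2$. We write $\Omega_*(\theta)$ for the resulting bordism groups, and $MT\theta$ for the Thom spectrum over $B$ of the negative of the rank four bundle.

We fix a $\theta$--structure $\ell$ on $M$ over the given map to $P$. It is a 3--connected map $M\to B$. The fibre of $\theta$ has no homotopy above degree two, and its second homotopy group is
\[
A'=\ker(w\colon A\to\Z/2).
\]
Let $\Aut(M)$ be the group of homotopy classes of self-equivalences of $B$ over $BSO(4)$ and under $\partial M$. By obstruction theory, each $f\in\Gamma(M)$ determines a unique $\varphi\in\Aut(M)$ with $\ell\circ Df\simeq\varphi\circ\ell$ relative to the boundary. The \emph{Torelli group} $I(M)$ is the kernel of this homomorphism $\Gamma(M)\to\Aut(M)$. If $M$ is simply connected and bounded by $S^3$, it is the kernel of the action on $H_2(M)$. These definitions stabilize (see Section \ref{theta-section}) to give an exact sequence
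\[
1\to I_\infty(M)\to\Gamma_\infty(M)\to\Aut_\infty(M).
\]

Let $U_g$ be the group of isometries of the hyperbolic Hermitian form on $\Lambda^{2g}$, and let $U=\colim U_g$. Its commutator subgroup is the perfect group $EU$ generated by the elementary matrices \cite[5.4.6]{HO}. The Hermitian $K$--groups $KU_k(\Lambda)=\pi_kBU^+$ in the degrees we need are
\[
KU_1(\Lambda)=U/EU,\qquad KU_2(\Lambda)=H_2(EU;\Z).
\]
Taking the monodromy of a family of 4--manifolds defines homomorphisms $\alpha_k\colon\pi_kMT\theta\to KU_k(\Lambda)$. Our main result is the following.

\begin{theorem}\label{main}
There are a group $\tI(M)$, a normal subgroup $D\subset\tI(M)$, and exact sequences
\begin{gather}
H^1(M,\partial M;A')\longrightarrow\tI(M)\longrightarrow I_\infty(M)\longrightarrow 1,\label{seq1}\\
\pi_2MT\theta\xrightarrow{\ \alpha_2\ }KU_2(\Lambda)\longrightarrow\tI(M)/D\longrightarrow\pi_1MT\theta\xrightarrow{\ \alpha_1\ }KU_1(\Lambda).\label{seq2}
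\end{gather}
The first map in \eqref{seq1} has central image. The group $D$ is trivial if $\pi$ has no element of order two, and in all cases its exponent divides $4$.
\end{theorem}

The cohomology group in \eqref{seq1} vanishes if $\pi_2M=0$. It also vanishes if $(M,\partial M)$ is 1--connected, as it is for every 2--handlebody. In these cases $\tI(M)=I_\infty(M)$. For $\pi=1$, the theorem of Giansiracusa and Saeki amounts to the statement that $\alpha_1$ is injective and $\alpha_2$ is surjective.

The cokernel of $\alpha_1$ controls the image of $\Gamma_\infty(M)$. Since $M$ may be replaced by any $M_g$, it is enough to consider elements of $\Aut(M)$.

\begin{theorem}\label{image}
An element $\varphi\in\Aut(M)$ is induced by an element of $\Gamma_\infty(M)$ if and only if
\begin{enumerate}
\item[$(i)$] the closed $\theta$--manifold $(M,\varphi\circ\ell)\cup-(M,\ell)$ is zero in $\Omega_4(\theta)$, and
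\item[$(ii)$] an obstruction $o(\varphi)\in\coker\alpha_1$, defined when $(i)$ holds, vanishes.
\end{enumerate}
\end{theorem}

We next evaluate \eqref{seq2} rationally. Let $KU_0(\Z)\cong\Z^2$ be the Grothendieck group of even unimodular lattices. For such a lattice $Q$, the action of $\pi$ on $\Lambda\otimes Q$ gives a map from $B\pi$ to the infinite loop space $BU^+$. These maps induce the \emph{assembly map}
\[
a\colon H_2(\pi;\Q)\otimes KU_0(\Z)\longrightarrow KU_2(\Lambda)\otimes\Q.
\]

\begin{theorem}\label{rational}
Suppose that $(M,\partial M)$ is 1--connected. Then $I_\infty(M)/D$ is nilpotent, and its rationalization is
\[
\coker a\ \cong\ (\Wh_2(\pi)\otimes\Q)^+\ \oplus\ \coker\big(H_2(\pi;\Q)\to L_2(\Z\pi)\otimes\Q\big).
\]
Here $+$ denotes the invariants of the involution induced by duality of modules.
\end{theorem}

Every finitely presented group occurs in this theorem. If $\pi$ is finite, the rank is the number of conjugate pairs of non-real irreducible characters. If $\pi$ is torsion-free and satisfies the Farrell--Jones conjectures, the answer is
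\[
H_6(\pi;\Q)\oplus H_{10}(\pi;\Q)\oplus H_{14}(\pi;\Q)\oplus\cdots.
\]
The same formula holds for the stabilization by $\CP^2\#\overline{\CP^2}$ used in \cite{Gia}; see Remark \ref{twisted}.

Our last result concerns Quinn's theorem. Following \cite{OPRW}, a \emph{stabilization} of a diffeomorphism is obtained by isotoping it to fix a ball, forming a connected sum with some $W_k$ in that ball, and extending by the identity. Singh \cite{Singh} found diffeomorphisms of 4--manifolds which are pseudo-isotopic but not isotopic to the identity. His examples come from pseudo-isotopies with vanishing $\Wh_2$ invariant, so they are stably trivial by Gabai's theorem. To our knowledge no example surviving stabilization was known.

\begin{theorem}\label{quinn-fails}
Let $p$ be an odd prime, let $X=S^1\times L(p,1)$, and let $M$ be the complement of an open ball in $X$. The subgroup of $\Gamma_\infty(M)$ of classes pseudo-isotopic to the identity contains an infinite-dimensional $\F_p$--vector space. For some $g$, the closed manifold $X\#W_g$ has a diffeomorphism which is smoothly pseudo-isotopic to the identity, and none of whose stabilizations is smoothly isotopic to the identity.
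\end{theorem}

The proof of Theorem \ref{main} has two steps. First, we keep the tangential 2--type of the \emph{unstabilized} manifold fixed while $g$ grows. A diffeomorphism preserving this structure acts on a free hyperbolic module, however complicated $\pi_2M$ may be. The theorem of Galatius and Randal-Williams \cite{GRW17} on stable moduli spaces then computes a quotient of the Torelli group. (They used such a theorem to abelianize mapping class groups in \cite{GRW16}.) Second, we show that little or nothing is lost in this quotient. Surgery and Gabai's theorem place the relevant classes in the third centre of a perfect group, which forces them to be central. Bordism over the 2--type has been used to study automorphisms of 4--manifolds since \cite{Kreck79}; see also \cite{HK}. The form of the answer is reminiscent of the high-dimensional theory of Weiss and Williams \cite{WW}, which we do not use.

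We do not determine $D$ when $\pi$ has elements of order two, and we do not evaluate the maps $\alpha_k$ integrally for general $\pi$.

\subsection*{Organization of the paper}
In Section \ref{theta-section} we construct the two exact sequences. Section \ref{tori-section} deals with mapping tori, and Section \ref{proof-section} completes the proofs of Theorems \ref{main} and \ref{image}. Theorem \ref{rational} is proved in Section \ref{rational-section}, and Theorem \ref{quinn-fails} in Section \ref{quinn-section}.

\section{The $\theta$--mapping class group}\label{theta-section}

Let $Y$ be a closed simply connected spin 4--manifold, and let $Y^\circ$ be the complement of an open ball. Given an oriented embedding $e\colon D^4\to\operatorname{int}M$, form $M\#Y$ by replacing $e(D^4)$ with $Y^\circ$. A fixed map $Y^\circ\to D^4$ which is the identity on the boundary gives a map $M\#Y\to M\to P$. The $\theta$--structure on the complement of the ball extends over $Y^\circ$ compatibly with this map, since $w_2(Y)=0$. The space of extensions is contractible, since $H^i(Y^\circ,\partial Y^\circ;\Z/2)=0$ for $i\le1$.

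The space of embeddings $e$ is equivalent to the oriented frame bundle $\Fr(M)$, so we obtain a family of $\theta$--manifolds over $\Fr(M)$. Its monodromy along a loop $\gamma$ is the \emph{push} of $Y$ along $\gamma$. With suitable conventions the push multiplies the classes of spheres in $Y^\circ$ by the image of $\gamma$ in $\pi$. It fixes the spheres which are disjoint from $Y^\circ$ and from $\gamma$.

Taking $Y=W_g$ gives a $\theta$--structure $\ell_g\colon M_g\to B$. We have
\[
\pi_2M_g=A\oplus F_g,
\]
where $F_g$ is the free module with hyperbolic basis $a_1,b_1,\dots,a_g,b_g$ given by the spheres in $W_g$. The two summands are orthogonal. The map $\ell_g$ is 2--connected, and its kernel on $\pi_2$ is $F_g$.

Let $\mathcal S_g$ be the space of $\theta$--structures on $M_g$ which agree with $\ell_g$ on the boundary. Let $\cM_g$ be the path component of $\ell_g$ in the homotopy quotient of $\mathcal S_g$ by $\Diff(M_g\fix\partial M_g)$. An element of $\pi_1\cM_g$ is represented by a diffeomorphism $f$ and a path in $\mathcal S_g$ from $\ell_g\circ Df$ to $\ell_g$. Put
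\[
\cM_\infty=\operatorname{hocolim}_g\cM_g,\qquad\Gamma^\theta=\pi_1\cM_\infty,\qquad G=[\Gamma^\theta,\Gamma^\theta].
\]
The following theorem holds in dimension four and for any fundamental group. Its hypotheses are that the boundary is nonempty and that $\ell_g$ is 2--connected.

\begin{theorem}[{\cite[Theorem 1.5]{GRW17}}]\label{grw}
The Pontryagin--Thom map from $\cM_\infty$ to a path component of $\Omega^\infty MT\theta$ is acyclic.
\end{theorem}

It follows that $G$ is perfect and that $\Gamma^\theta/G\cong\pi_1MT\theta$. Moreover, the covering space of $\cM_\infty$ corresponding to $G$ has second homology group $\pi_2MT\theta$. Hopf's theorem therefore gives a surjection
\begin{equation}\label{hopf}
\pi_2MT\theta\longrightarrow H_2(G;\Z).
\end{equation}

An element of $\pi_1\cM_g$ acts trivially on $\pi$, and it preserves the kernel $F_g$ and the intersection form. This defines a homomorphism $\Gamma^\theta\to U$. Passing to plus constructions gives a map $\Omega^\infty_0MT\theta\to BU^+$, and $\alpha_k$ is the induced map on $\pi_k$. We define
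\[
\tI(M)=\ker(\Gamma^\theta\to U),\qquad N=\tI(M)\cap G,\qquad D=[N,G].
\]

The next lemma is a version of a result of Cappell and Shaneson \cite{CS}.

\begin{lemma}\label{elementary}
The homomorphism $G\to EU$ is surjective.
\end{lemma}
\begin{proof}
An element $x\in\Lambda$ with $x+\bar x=0$ has the form $y-\bar y$. Hence the elementary matrices involving a single hyperbolic plane are commutators of those involving two. So $EU$ is generated by the matrices $e_{ij}(\gamma)$ with $\gamma\in\pi$, where $i$ and $j$ index basis vectors in different planes.

The integral matrix $e_{ij}(1)$ is induced by a diffeomorphism supported in $W_g^\circ$, by Wall's theorem \cite{Wall64a}. This diffeomorphism preserves the $\theta$--structure, by the uniqueness noted at the start of the section. Conjugating by a push of one copy of $S^2\times S^2$ yields $e_{ij}(\gamma)$. Thus the image of $\Gamma^\theta$ contains $EU$. Since $EU$ is perfect, it is the image of $G$.
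\end{proof}

\begin{proposition}\label{five-term}
The sequence \eqref{seq2} is exact, with $N/D\cong\coker\alpha_2$ and $\tI(M)/N\cong\ker\alpha_1$. The subgroup $N/D$ is central in $\tI(M)/D$. The image of $\Gamma^\theta$ in $U$ is the preimage of $\operatorname{im}\alpha_1$.
\end{proposition}
\begin{proof}
By Lemma \ref{elementary} there is an extension $N\to G\to EU$. Its five-term exact sequence ends with
\[
H_2(G)\to H_2(EU)\to N/[N,G]\to H_1(G)=0.
\]
Together with \eqref{hopf} this gives $N/D\cong\coker\alpha_2$. The isomorphism respects conjugation by $\Gamma^\theta$, and $\tI(M)$ acts trivially on $EU$, so $N/D$ is central in $\tI(M)/D$. The remaining statements follow from $\Gamma^\theta/G\cong\pi_1MT\theta$ and the surjectivity of $G\to EU$.
\end{proof}

To relate $\tI(M)$ to the Torelli group we need the 2--type of $M_g$. Let $\cK_g$ be the weak product of copies of $\CP^\infty$ indexed by the free $\pi$--set $\pi\times\{a_1,\dots,b_g\}$. This is a $K(F_g,2)$ on which $\pi$ acts by permuting the factors. Put
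\[
P_g=\widetilde P\times_\pi\cK_g,
\]
where $\widetilde P$ is the universal cover. Homotopy classes of lifts to $P_g$ of a map to $P$ correspond to degree two cohomology classes with coefficients in $F_g$. Let
\[
u_g\in H^2(M_g,\partial M_g;F_g)\cong H_2(M_g;F_g)\cong\pi_2M_g\otimes_\Lambda F_g
\]
correspond to $\sum_i(a_i\otimes b_i+b_i\otimes a_i)$. On $\pi_2M_g$ the class $u_g$ is the projection onto $F_g$. Hence the lift $M_g\to P_g$ which it defines is the second Postnikov stage. Pulling back $B$ to $P_g$ gives the tangential 2--type $\theta_g\colon B_g\to BSO(4)$ of $M_g$. This construction is natural in $B$, so it defines homomorphisms $\Aut(M)\to\Aut(M_g)$, written $\varphi\mapsto\varphi_g$. The group $\Aut_\infty(M)$ is the colimit of the resulting system.

\begin{lemma}\label{lift}
Let $\varphi\in\Aut(M)$, and let $f\in\Gamma(M_g)$ be given with a homotopy $\ell_g\circ Df\simeq\varphi\circ\ell_g$ relative to the boundary. Then $f$ preserves $F_g$. It induces $\varphi_g$ if and only if it fixes all the classes $a_i$ and $b_i$, and in that case the homotopy lifts to a homotopy of $\theta_g$--structures.
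\end{lemma}
\begin{proof}
The first statement holds because $F_g$ is the kernel of $\ell_g$ on $\pi_2$. The obstruction to lifting the homotopy is the difference between $f^*u_g$ and $u_g$, where the coefficients are identified by means of $\varphi_*\colon\pi\to\pi$. If $f$ fixes the $a_i$ and $b_i$, then it fixes the class dual to $u_g$, so the obstruction vanishes. The converse follows by applying $\pi_2$.
\end{proof}

In particular the maps $\Gamma(M_g)\to\Aut(M_g)$ are compatible with stabilization.

\begin{proposition}\label{forget}
The sequence \eqref{seq1} is exact. The kernel of $\Gamma^\theta\to\Gamma_\infty(M)$ is the image of $H^1(M,\partial M;A')$, and it is central in $\Gamma^\theta$.
\end{proposition}
\begin{proof}
By Lemma \ref{lift} with $\varphi=1$, a mapping class lies in $I(M_g)$ if and only if it preserves $\ell_g$ up to homotopy and is the identity on $F_g$. So $\tI(M)$ maps onto $I_\infty(M)$.

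The kernel of $\pi_1\cM_g\to\Gamma(M_g)$ is the image of $\pi_1\mathcal S_g$. The fibre of $\theta$ has only $\pi_1$ and $\pi_2=A'$. Since $M_g$ is connected and has nonempty boundary, obstruction theory gives
\[
\pi_1\mathcal S_g\cong H^1(M_g,\partial M_g;A')\cong H^1(B,\partial M;A').
\]
The second isomorphism is induced by the 2--connected map $\ell_g$. It shows that the group is independent of $g$. It also shows that $\pi_1\cM_g$ acts trivially on it, since $\ell_g\circ Df\simeq\ell_g$ relative to the boundary. This action induces conjugation on the image, which is therefore central.
\end{proof}

\section{Mapping tori}\label{tori-section}

For a diffeomorphism $f$ of $M_g$, let $T_f$ be the closed 5--manifold obtained from the mapping torus by gluing in $\partial M\times D^2$. A homotopy from a $\theta$--structure to its pullback by $f$ gives $T_f$ a $\theta$--structure; here the circle has the bounding spin structure. A family over a pair of pants shows that the bordism class is additive under composition. We thus have a homomorphism $\pi_1\cM_g\to\Omega_5(\theta)$, and the same construction applies to $\theta_g$--structures.

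\begin{lemma}\label{bordism}
The kernel of $\Omega_5(\theta_g)\to\Omega_5(\theta)$ is annihilated by $2$. It vanishes if $\pi$ has no element of order two.
\end{lemma}
\begin{proof}
Let $\mathbf T$ be the Thom spectrum of $w$--twisted spin bordism of $\widetilde P$, with its action of $\pi$. The base point of $\cK_g$ splits the map in question, and the kernel is
\[
\pi_5\big((\mathbf T\wedge\cK_g)_{h\pi}\big).
\]
Filter $\cK_g$ by the number of coordinates different from the base point. The $j$th quotient is a wedge of copies of $(\CP^\infty)^{\wedge j}$, one for each $j$--element subset of the indexing set. It is $(2j-1)$--connected, so only $j=1$ and $j=2$ can contribute.

Since $MSpin\wedge\CP^\infty\simeq\Sigma^2MSpin^c$, filtering $\mathbf T$ by the cells of $\widetilde P$ gives a spectral sequence
\[
\widetilde H_s\big(\widetilde P_+\wedge(\CP^\infty)^{\wedge(j-1)};\Omega_t^{Spin^c}\big)\Longrightarrow\pi_{s+t+2}\big(\mathbf T\wedge(\CP^\infty)^{\wedge j}\big).
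\]
The groups $\Omega_t^{Spin^c}$ for $t=0,1,2,3$ are $\Z,0,\Z,0$. The space $\widetilde P=K(A,2)$ has no integral homology in degrees $1$ and $3$. Consequently $\pi_5(\mathbf T\wedge(\CP^\infty)^{\wedge j})=0$ for $j=1,2$, and free orbits of subsets contribute nothing.

One-element subsets have trivial stabilizer. A two-element subset can have a nontrivial stabilizer only if this is a subgroup $C$ of order two. The spectrum $\mathbf T\wedge\CP^\infty\wedge\CP^\infty$ is 3--connected and has $\pi_5=0$. Hence $\pi_5$ of its homotopy orbits under $C$ is $H_1(C;\pi_4)$, which is annihilated by $2$. The kernel is a subquotient of a direct sum of such groups.
\end{proof}

We now bring in surgery on the 5--manifold $V=M_g\times I$. Let $\mathcal S^s(V)$ be its smooth simple structure set relative to the boundary. This is a group under stacking in the $I$ direction. Wall's action on the identity structure is a homomorphism
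\[
\omega\colon L_6^s(\Lambda)\to\mathcal S^s(V),
\]
whose image consists of the structures with trivial normal invariant \cite[Chapter 10]{Wall99}.

For a diffeomorphism $f$ of $M_g$, let $\hat f$ be the diffeomorphism of $\partial V$ which is $f$ on $M_g\times1$ and the identity elsewhere. We say that $y\in L_6^s(\Lambda)$ \emph{produces} $f$ if $\omega(y)$ is represented by a map $\psi\colon V\to V$ with $\psi|_{\partial V}=\hat f$.

\begin{lemma}\label{produce}
\begin{enumerate}
\item[$(i)$] The pairs $(f,y)$ such that $y$ produces $f$ form a subgroup of $\Gamma(M_g)\times L_6^s(\Lambda)$. These subgroups are preserved by stabilization.
\item[$(ii)$] If $0$ produces $f$, then $f$ is pseudo-isotopic to the identity.
\item[$(iii)$] If $y$ produces $f$ and $h\in\Gamma(M_g)$ acts trivially on $\pi$, then $y$ produces $hfh^{-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Stacking two structures composes the diffeomorphisms, and reflecting the interval inverts them. A normal cobordism relative to the boundary extends by a product over the part added in stabilization, with the same surgery obstruction. This proves $(i)$. In $(ii)$, the $s$--cobordism theorem in dimension six shows that $\psi$ is homotopic relative to the boundary to a diffeomorphism, and this is a pseudo-isotopy. For $(iii)$, conjugate $\psi$ and the normal cobordism by $h\times\id$. The surgery obstruction changes by the automorphism of $L_6^s(\Lambda)$ induced by $h_*=\id$.
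\end{proof}

\begin{lemma}\label{surgery}
Suppose that $f$ preserves the $\theta_g$--structure of $M_g$, by a homotopy for which $[T_f]=0$ in $\Omega_5(\theta_g)$. Then $f$ is produced by some element of $L_6^s(\Lambda)$.
\end{lemma}
\begin{proof}
Let $Z$ be a null-bordism. The space $P_g$ has the homotopy type of a complex with finite 3--skeleton, since $M_g\to P_g$ is 3--connected. By surgery below the middle dimension we may therefore assume that $Z\to P_g$ is 3--connected.

The manifold $T_f$ is the union of two copies of $V$ along $\hat f$. We regard $Z$ as a cobordism from $V_0=V$ to $V_1\cong V$ with side boundary $\partial V\times I$. Each inclusion $V_i\to Z$ is an isomorphism on $\pi_1$ and $\pi_2$, as one sees by composing with $Z\to P_g$. Thus both pairs $(Z,V_i)$ are 2--connected. By duality,
\begin{equation}\label{vanish}
H^k(Z,V_0;R)=0\quad\text{for }k\neq3\text{ and every $\Lambda$--module }R.
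\end{equation}

We extend the projection $V_0\cup(\partial V\times I)\to M_g$ to a map $r\colon Z\to M_g$. By \eqref{vanish} the only obstruction lies in
\[
H^3(Z,V_0;\pi_2M_g)=\operatorname{Hom}_\Lambda(\pi_3(Z,V_0),\pi_2M_g).
\]
It is the boundary homomorphism, which is zero because $\pi_2V_0\to\pi_2Z$ is injective. So $r$ exists. Since $\pi_3BO=0$, \eqref{vanish} also shows that the stable normal bundle of $Z$ is isomorphic to $r^*\nu_{M_g}$, by an isomorphism extending the given one over $V_0\cup(\partial V\times I)$.

Adding two interval coordinates to $r$ gives a degree one normal map $Z\to V\times I$ which is the identity on $V_0\cup(\partial V\times I)$ and sends $V_1$ to $V\times1$. Its restriction $\psi\colon V_1\to V$ is $\hat f$ on the boundary. It is a simple homotopy equivalence, because it is the identity on $M_g\times0$. Hence $\psi$ is a structure with trivial normal invariant, and so lies in the image of $\omega$.
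\end{proof}

\section{The proofs of Theorems \ref{main} and \ref{image}}\label{proof-section}

Hatcher and Wagoner \cite{HW} define a homomorphism $\Sigma$ from the group of pseudo-isotopies of $M$ to $\Wh_2(\pi)$, natural with respect to diffeomorphisms.

\begin{theorem}[{\cite[Theorem 2.5]{Gabai}}]\label{gabai}
If $f\in\Diff(M\fix\partial M)$ is the end of a pseudo-isotopy $\Phi$ with $\Sigma(\Phi)=0$, then some stabilization of $f$ is isotopic to the identity.
\end{theorem}

\begin{remark}\label{ball}
The conclusion implies that $f$ is trivial in $\Gamma_\infty(M)$. Indeed, restriction to a ball is a fibration from $\Diff(M\fix\partial M)$ to a space equivalent to $\Fr(M)$. Hence any stabilization of $f$ by $W_k$ is, up to conjugacy and isotopy, the image of $f$ in $\Gamma(M_k)$ composed with the push of $W_k$ along a loop $\gamma$ in $\Fr(M)$. If this is trivial and $k\ge1$, its action on $F_k$ shows that $\gamma$ is trivial in $\pi$. The push is then a power of the Dehn twist around $\partial W_k^\circ$, and this twist is isotopic to the identity by \cite[\S3]{Gia}.
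\end{remark}

\begin{proposition}\label{central}
If $\pi$ has no element of order two, then $N$ is central in $G$, and the mapping class underlying any element of $N$ is produced by an element of $L_6^s(\Lambda)$. For arbitrary $\pi$, the square of every element of $N$ is central in $G$.
\end{proposition}
\begin{proof}
Let $f\in N$. Put $f_1=f$ if $\pi$ has no element of order two, and $f_1=f^2$ otherwise. Let $h,h'\in G$. Choose $g$ so large that $f$, $h$ and $h'$ come from $\pi_1\cM_g$, and that $f$ is a product of commutators there. Then $[T_f]=0$ in $\Omega_5(\theta)$.

Since $f$ is the identity on $F_g$, Lemma \ref{lift} lifts the $\theta$--structure on $T_f$ to a $\theta_g$--structure. Its class lies in the kernel considered in Lemma \ref{bordism}. Therefore $[T_{f_1}]=0$ in $\Omega_5(\theta_g)$, and by Lemma \ref{surgery} some $y$ produces $f_1$.

The element $h$ acts trivially on $\pi$. By Lemma \ref{produce} the same $y$ produces $hf_1h^{-1}$, so $0$ produces $[h,f_1]$. Thus $[h,f_1]$ is the end of a pseudo-isotopy $\Phi$. The element $h'$ also acts trivially on $\pi$, so
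\[
\Sigma\big([h'\times\id,\Phi]\big)=h'_*\Sigma(\Phi)-\Sigma(\Phi)=0.
\]
By Theorem \ref{gabai} and Remark \ref{ball}, the element $[h',[h,f_1]]$ is trivial in $\Gamma_\infty(M)$. By Proposition \ref{forget} it is central in $G$.

We have shown that $f_1$ lies in the third term of the upper central series of $G$. For a perfect group this series is constant from the centre onwards (Gr\"un's lemma). Hence $f_1$ is central.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The two exact sequences are given by Propositions \ref{five-term} and \ref{forget}. If $\pi$ has no element of order two, then $D=[N,G]$ is trivial by Proposition \ref{central}.

In general, the quotient of $N$ by its intersection with the centre of $G$ has exponent dividing $2$, so it is abelian. Commutators in $N$ are therefore central, and $[x,y]^2=[x^2,y]=1$ for $x,y\in N$. It follows that
\[
(xy)^4=x^4y^4[y,x]^6=x^4y^4.
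\]
So $x\mapsto x^4$ is a homomorphism from $N$ to the centre of $G$. It is invariant under conjugation by $G$, and hence vanishes on $D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{image}]
We use Kreck's stable diffeomorphism theorem \cite[Theorem 2]{Kreck99}. For two 4--manifolds with 2--connected $\theta$--structures agreeing on a common boundary, it says that the identity of the boundary extends to a stable diffeomorphism respecting the structures if and only if the union is null-bordant. Thus $(i)$ holds if and only if, for some $g$, there is an $f\in\Gamma(M_g)$ with $\ell_g\circ Df\simeq\varphi\circ\ell_g$. In particular $(i)$ is necessary.

Given such an $f$, the images of the $a_i$ and $b_i$ form a hyperbolic basis of $F_g$, and so define a matrix $u\in U_g$. The other choices of $f$ are obtained, after stabilization, by composing with elements of $\Gamma^\theta$. By Proposition \ref{five-term}, the class $o(\varphi)$ of $u$ in $\coker\alpha_1$ is well defined, and it vanishes if and only if $f$ can be chosen with $u=1$. By Lemma \ref{lift}, the last condition says that $f$ induces $\varphi_g$.
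\end{proof}

\section{The rational Torelli group}\label{rational-section}

We begin with the naturality of the maps $\alpha_k$.

\begin{lemma}\label{natural}
Let $M'\subset M_m$ be a compact connected submanifold of codimension zero which contains a neighbourhood of the base point. Mark the objects associated with $M'$ by a prime. Then the maps $MT\theta'\to MT\theta$ and $\Lambda'\to\Lambda$ induced by $M'\subset M_m\to M$ intertwine $\alpha_k'$ and $\alpha_k$.
\end{lemma}
\begin{proof}
Gluing on the complement of $M'$ gives maps $\cM'_g\to\cM_{m+g}$. Under the Pontryagin--Thom maps these correspond, up to translation, to $MT\theta'\to MT\theta$. A loop in $\cM'_g$ acts on the last $g$ hyperbolic planes of $F_{m+g}$ by extension of scalars. It therefore preserves their orthogonal complement $\pi_2M_m$. It acts trivially on this complement, because it preserves the map $M_{m+g}\to M_m\to P_m$ up to homotopy. So its matrix in $U_{m+g}$ is obtained by extending scalars and adding an identity block. Adding such a block induces the identity on $KU_k(\Lambda)$.
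\end{proof}

For the rest of this section $(M,\partial M)$ is 1--connected, and homology has rational coefficients unless others are shown.

\begin{lemma}\label{postnikov}
We have $H_5(P)=0$, and $H_6(\widetilde P)\to H_6(P)$ is surjective.
\end{lemma}
\begin{proof}
Write $A_\Q=A\otimes\Q$, and let $\delta\in H^3(\pi;A_\Q)$ be the $k$--invariant. By duality, $H_j(M;R)=0$ for $j\geq3$ and all local coefficients $R$. The spectral sequence of the universal cover of $M$ has two rows, and it shows that
\[
\delta\cap-\colon H_j(\pi;R)\to H_{j-3}(\pi;A_\Q\otimes R)
\]
is an isomorphism for $j\geq4$ and every $\Q\pi$--module $R$.

Applying this twice, we find that cap product with $\delta\cup\delta$ is an isomorphism $H_{j+6}(\pi)\to H_j(\pi;A_\Q\otimes A_\Q)$ for $j\geq1$. Since $\delta$ has odd degree, interchanging the two factors of $A_\Q$ changes the sign of $\delta\cup\delta$. Hence $H_j(\pi;S^2A_\Q)=0$ for $j\ge1$.

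The Serre spectral sequence of $P\to B\pi$ has $E^2_{s,2t}=H_s(\pi;S^tA_\Q)$ and no odd rows. The differential $d^3$ out of the bottom row is $\delta\cap-$. So the bottom two nonzero rows cancel in total degrees $5$ and $6$, and the terms $E^2_{1,4}$ and $E^2_{2,4}$ vanish. In these degrees only a quotient of $E^2_{0,6}=H_6(\widetilde P)_\pi$ remains.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rational}]
Rationally $B$ is $P\times BSO(4)$. Thus for $k=1,2$,
\begin{equation}\label{coords}
\pi_kMT\theta\otimes\Q\cong H_{k+4}(B)\cong H_{k+4}(P)\oplus H_k(P)\oplus H_k(P).
\end{equation}
For a family over a closed $k$--manifold, the last two coordinates are obtained by capping the fundamental class of the total space with the vertical Euler class and first Pontryagin class. (The total space is closed up with the trivial family.)

\emph{The summand $H_6(P)$.} We claim that $\alpha_2\otimes\Q$ vanishes on it. By Lemma \ref{postnikov}, any of its elements is a combination of products of finitely many classes $x_i\in A$. Represent these by generically immersed spheres. Near a double point the spheres meet the boundary of a small ball in a Hopf link, and this link bounds disjoint discs in $W_1^\circ$. Replacing each such ball by $W_1^\circ$, we obtain disjoint embedded spheres in some $M_m$ which map to the $x_i$.

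Let $M'$ be a neighbourhood of these spheres and of arcs joining them to the base point. It is simply connected, and our class comes from $\pi_2MT\theta'\otimes\Q$. The claim follows from Lemma \ref{natural}, since $KU_2(\Z)\otimes\Q=0$ by Borel's theorem \cite{Borel}.

\emph{Pushing families.} Let $Y$ be $S^2\times S^2$, the $K3$ surface, or a connected sum of these. By Wall \cite{Wall64b}, $Y$ is a connected summand of some $W_g$. Pushing $Y$ along a map from a closed oriented $k$--manifold $S$ to $\Fr(M)$ therefore gives a class $[Y,S]\in H_k(\cM_\infty)$. In a neighbourhood of the moving summand the family is the product $Y^\circ\times S$. Hence its last two coordinates in \eqref{coords} are
\begin{equation}\label{numbers}
(\chi(Y)-2)\,[S]\qquad\text{and}\qquad3\sigma(Y)\,[S].
\end{equation}
The coefficients are $(2,0)$ for $S^2\times S^2$ and $(22,-48)$ for $K3$. For $k=1,2$ the classes $[S]$ span $H_k(P)=H_k(M)$, since a surface in $M$ lifts to $\Fr(M)$ whenever $w_2(M)$ vanishes on it.

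\emph{The map $\alpha_1$.} Since $H_5(P)=0$, pushes of $S^2\times S^2$ and $K3$ identify $\pi_1MT\theta\otimes\Q$ with $H_1(\pi)^2$. A homomorphism $\phi\colon\pi\to\Z$ turns a matrix in $U_g$ into a loop in the Lie group $U(g,g)$, and so gives a homomorphism
\[
KU_1(\Lambda)\to\pi_1U(g,g)=\Z^2.
\]
This sends the push of $Y$ along $\gamma$ to $\pm\phi(\gamma)(b^+(Y),b^-(Y))$. The vectors $(1,1)$ and $(3,19)$ are independent, so $\alpha_1\otimes\Q$ is injective.

\emph{The map $\alpha_2$.} For a connected infinite loop space, $H_2$ is the direct sum of $\pi_2\otimes\Q$ and the second exterior power of $\pi_1\otimes\Q$. The doubling map acts by $2$ on the first summand and by $4$ on the second. For a surface $S$, consider
\[
z=4[Y,S]-[Y\#Y,S]\in H_2(\cM_\infty)=H_2(\Omega^\infty_0MT\theta).
\]
By \eqref{numbers} with $k=1$, pushing $Y\#Y$ induces twice the map $H_1(S)\to\pi_1MT\theta\otimes\Q$ induced by pushing $Y$. So the component of $z$ in the exterior power vanishes, and $z\in\pi_2MT\theta\otimes\Q$. Its last two coordinates are twice those in \eqref{numbers}. Thus the classes $z$, together with $H_6(P)$, span $\pi_2MT\theta\otimes\Q$.

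The monodromy of the family $[Y,S]$ is the action of $\pi$ on $\Lambda\otimes H_2(Y;\Z)$, and that of $[Y\#Y,S]$ is the block sum of two copies of it. Applying the description of the doubling map to $BU^+$, we get
\[
\alpha_2(z)=2\,a\big([S]\otimes H_2(Y;\Z)\big).
\]
The map $H_2(M)\to H_2(\pi)$ is onto, and the two lattices span $KU_0(\Z)\otimes\Q$. Hence $\alpha_2\otimes\Q$ and $a$ have the same image.

By Proposition \ref{five-term}, $I_\infty(M)/D$ is a central extension of the abelian torsion group $\ker\alpha_1$ by $\coker\alpha_2$. It is therefore nilpotent, with rationalization $\coker a$. Finally, the forgetful map and the map to $L$--theory give a natural splitting
\[
KU_2(\Lambda)\otimes\Q\cong(K_2(\Lambda)\otimes\Q)^+\oplus(L_2(\Lambda)\otimes\Q),
\]
which is valid without assuming that $2$ is invertible in the ring \cite{CDH, HS}. The splitting commutes with assembly, and on $KU_0(\Z)\otimes\Q$ it is given by rank and signature. So $a$ is the sum of the two assembly maps from $H_2(\pi)$. The cokernel of the first is $(\Wh_2(\pi)\otimes\Q)^+$, which gives the stated formula.
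\end{proof}

\begin{remark}\label{twisted}
Let $C=\CP^2\#\overline{\CP^2}$. Since $C\#C\cong C\#W_1$, the mapping class group stabilized with respect to $C$ is the colimit over $n$ of the groups $\Gamma_\infty(M\#nC)$. Theorem \ref{main}, which is natural by the construction in Lemma \ref{natural}, applies to each term. The identification in Theorem \ref{rational} commutes with the maps in this system, so that theorem holds unchanged for the colimit.
\end{remark}

\section{Pseudo-isotopy and stable isotopy}\label{quinn-section}

In this section $p$ is an odd prime, $\pi=\Z\times\Z/p$ and $R=\Z[\Z/p]$, so that $\Lambda=R[t,t^{-1}]$.

\begin{lemma}\label{nil}
The group $KU_2(\Lambda)$ contains an infinite-dimensional $\F_p$--vector space.
\end{lemma}
\begin{proof}
We recall the standard calculation of $NK_2(R)$. Let $J_1$ be the augmentation ideal of $R[x]$ and let $J_2$ be the ideal generated by the norm element. Then $J_1\cap J_2=0$. The quotients by $J_1$, $J_2$ and $J_1+J_2$ are polynomial rings over the regular rings $\Z$, $\Z[\zeta_p]$ and $\F_p$. So $NK_2(R)$ is the reduced part of the birelative group, which by \cite{GL} is
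\[
K_2(R[x];J_1,J_2)\cong J_1/J_1^2\otimes_{\F_p[x]}J_2/J_2^2\cong\F_p[x].
\]
Thus $NK_2(R)\cong x\F_p[x]$.

By the fundamental theorem of $K$--theory, $K_2(\Lambda)$ has two direct summands isomorphic to $NK_2(R)$, coming from $R[t]$ and $R[t^{-1}]$. The duality involution $\tau$ interchanges them. The composite
\[
K_2(\Lambda)\longrightarrow KU_2(\Lambda)\longrightarrow K_2(\Lambda)
\]
of the hyperbolic and forgetful maps is $1+\tau$, and so it is injective on either summand.
\end{proof}

\begin{proof}[Proof of Theorem \ref{quinn-fails}]
The manifold $M$ is spin and has $\pi_2M=0$. So $B=B\pi\times BSpin(4)$ has finite type, and $\pi_2MT\theta$ is finitely generated. We have $D=1$ by Theorem \ref{main}, and $\Gamma^\theta\to\Gamma_\infty(M)$ is injective by Proposition \ref{forget}. Hence $N\cong\coker\alpha_2$ is a subgroup of $\Gamma_\infty(M)$. By Lemma \ref{nil} it contains an infinite-dimensional $\F_p$--vector space $E$.

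By Proposition \ref{central} and Lemma \ref{produce}, the quotient of $N$ by the classes pseudo-isotopic to the identity is a subquotient of
\[
L_6^s(\Lambda)\cong L_6^s(R)\oplus L_5^h(R).
\]
Here we have used Shaneson's splitting \cite{Shaneson}. The $L$--groups of a finite group are finitely generated \cite[Chapter 13A]{Wall99}. So the classes pseudo-isotopic to the identity form a subspace of finite index in $E$. This proves the first assertion.

Represent a nonzero element of this subspace by a diffeomorphism $f$ of $M_g$, with $g\geq1$, which is pseudo-isotopic to the identity relative to the boundary. Its extension by the identity to $X\#W_g$ is also pseudo-isotopic to the identity. Suppose that a stabilization of this extension by $W_k$ is isotopic to the identity. We may assume that $k\ge1$. As in Remark \ref{ball}, that stabilization is represented by $\rho f\in\Gamma(M_{g+k})$, where $\rho$ is a push of $W_k$.

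The kernel of $\Gamma(M_{g+k})\to\Gamma(X\#W_{g+k})$ consists of the classes obtained by pushing the deleted ball along loops $\gamma$ in the frame bundle. So $\rho f$ is such a class. It acts on $F_g$ as multiplication by the image of $\gamma$ in $\pi$. But $\rho$ and $f$ both fix $F_g$, so this image is trivial, and $\rho f$ is a power of the Dehn twist around $\partial M$. In particular $\rho$ fixes the spheres of $W_k$, and then $\rho=1$ by the argument of Remark \ref{ball}. Thus $f$ has order at most two in $\Gamma_\infty(M)$. This is a contradiction, since its order is $p$.
\end{proof}

\end{document}
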